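\documentclass[10pt]{amsart}
\usepackage{times,amsmath,amssymb,amsthm}
\usepackage[T1]{fontenc}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\def\C{\mathbb{C}}\def\Q{\mathbb{Q}}\def\R{\mathbb{R}}\def\Z{\mathbb{Z}}\def\PP{\mathbb{P}}
\def\cB{\mathcal{B}}\def\cE{\mathcal{E}}\def\cH{\mathcal{H}}\def\cO{\mathcal{O}}
\def\cR{\mathcal{R}}\def\cT{\mathcal{T}}\def\cV{\mathcal{V}}
\def\fg{\mathfrak{g}}\def\fk{\mathfrak{k}}\def\ft{\mathfrak{t}}\def\fz{\mathfrak{z}}
\DeclareMathOperator{\ad}{ad}\DeclareMathOperator{\tr}{tr}\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\Ext}{Ext}\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Pic}{Pic}\DeclareMathOperator{\Bun}{Bun}

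\begin{document}

\title[Ergodicity on character varieties of punctured spheres]{The mapping class group action on compact character varieties of punctured spheres}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We solve Goldman's ergodicity problem in genus zero for irreducible representations in $SU(N)$: whatever the local monodromies, the pure mapping class group acts either ergodically or trivially. The second possibility occurs in positive dimension for every number of punctures. For any compact simply connected simple group, the action is ergodic as soon as four local monodromies are regular.
\end{abstract}
\maketitle

\tableofcontents

\section{Compact character varieties of punctured spheres}

\subsection{Definition and notations}

Let $K$ be a compact, simply connected, simple Lie group. We write $\fk$ for its Lie algebra, $\fg=\fk\otimes\C$, and $\langle\cdot,\cdot\rangle$ for an invariant scalar product on $\fk$, extended bilinearly to $\fg$. Let $\ft\subset\fk$ be a Cartan subalgebra and $R$ the set of roots, normalized so that $\exp\theta$ acts on $\fg_\alpha$ by $e^{2\pi i\alpha(\theta)}$ for $\theta\in\ft$. Each conjugacy class of $K$ contains $\exp\theta$ for a unique $\theta$ in the closed fundamental alcove. The class is \emph{regular} if $\theta$ is interior to the alcove.

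Let $S$ be a sphere with $n\geq4$ punctures, so that $\pi_1(S)=\langle c_1,\dots,c_n\mid c_1\cdots c_n=1\rangle$. Let $\Gamma$ be its pure mapping class group. A homomorphism $\rho:\pi_1(S)\to K$ is \emph{irreducible} if the centralizer of its image is the center of $K$. For $SU(N)$ this is the usual notion.

\begin{definition}
Given conjugacy classes $C_1,\dots,C_n$ of $K$, let $\cR$ be the set of irreducible $\rho$ with $\rho(c_i)\in C_i$ for all $i$. We put $M=\cR/K$, and we always assume that $M$ is not empty.
\end{definition}

\subsection{Basic properties of $M$}\label{ss.basic}

The space $M$ is a connected real analytic manifold with a $\Gamma$-invariant symplectic form $\omega$: see \cite{GHJW}, and \cite{AMM}, \cite{SL} for connectedness. Ergodicity will refer to the symplectic volume. The $K$-invariant polynomials embed $M$ as a semialgebraic subset of a Euclidean space, and $\Gamma$ acts by polynomial maps.

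The tangent space $T_\rho M$ is the image of $H^1_c(S,\fk_\rho)$ in $H^1(S,\fk_\rho)$, and $\omega$ is the cup product. Let $X=\PP^1\setminus D$, $D=\{z_1,\dots,z_n\}$, be a point of the Teichm\"uller space of $S$. Denote by $\cH(X,\rho)$ the space of square integrable holomorphic $1$-forms on $X$ with values in the flat bundle $\fg_\rho$. By Hodge theory \cite{Zu}, each $u\in T_\rho M$ is the class of $\Phi_u+\overline{\Phi_u}$ for a unique $\Phi_u\in\cH(X,\rho)$, and $u\mapsto\Phi_u$ is bijective.

The \emph{Hodge norm} $\|u\|_X$ is the $L^2$-norm of this representative. It is also the smallest $L^2$-norm of a closed form representing $u$. It defines a Riemannian metric $g_X$ on $M$ compatible with $\omega$. In particular, the volume form of $g_X$ is the symplectic one, for every $X$.

For $\Phi,\Psi\in\cH(X,\rho)$, we set
$$q(\Phi,\Psi):=\langle\Phi,\Psi\rangle .$$
This is an integrable holomorphic quadratic differential on $X$.

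\subsection{The ergodicity problem}

Goldman \cite{Go97} proved that mapping class groups act ergodically on the relative character varieties of all surfaces when the target is locally a product of copies of $SU(2)$ and $U(1)$, and he proposed to extend this to all compact groups. Pickrell and Xia \cite{PX1}, \cite{PX2} did so in genus at least two. In genus one, they treated almost all boundary conditions, and Goldman, Lawton and Xia \cite{GLX} treated $SU(3)$ on the one-holed torus. These proofs use a handle. In genus zero, we know of no general result for compact groups of rank at least two.

\begin{remark}
The closest result in genus zero is due to Maret \cite{Ma}, who proved ergodicity on the compact Deroin--Tholozan components for $PSL(2,\R)$.
\end{remark}

\begin{remark}
The case $n=3$ has to be excluded: the group $\Gamma$ is then trivial, while $M$ can have positive dimension.
\end{remark}

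\subsection{Statement of the main results}

\begin{theorem}\label{t.A}
Let $K=SU(N)$, let $C_1,\dots,C_n$ be arbitrary, and suppose that $\dim M>0$. The following are equivalent:
\begin{itemize}
\item[(a)] $\Gamma$ acts ergodically on $M$;
\item[(b)] $\Gamma$ acts non-trivially on $M$;
\item[(c)] for some simple closed curve $\gamma$, the conjugacy class of $\rho(\gamma)$ is not constant on $M$;
\item[(d)] $q$ is not identically zero on $\cH(X,\rho)$ for some $X$ and some $\rho$.
\end{itemize}
\end{theorem}

The equivalent conditions can fail, so the direct extension of Goldman's theorem to $SU(N)$ is false for every $n$.

\begin{theorem}\label{t.B}
For every $n\geq4$, there are non-central classes $C_1,\dots,C_n$ in $SU(3n-3)$ such that $\dim M=2$ and $\Gamma$ acts trivially on $M$.
\end{theorem}

For the other simple groups we obtain sufficient conditions, and not a full dichotomy.

\begin{theorem}\label{t.C}
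For any $K$, the action of $\Gamma$ on $M$ is ergodic in each of the following cases:
\begin{itemize}
\item[(i)] at least four of the classes $C_i$ are regular;
\item[(ii)] at least $5|R|$ of the classes $C_i$ contain an element $\exp\theta$, $\theta\in\ft$, with $\alpha(\theta)\notin\Z$ for some long root $\alpha$.
\end{itemize}
\end{theorem}

When $K$ is simply laced, (ii) says that at least $5|R|$ of the classes are non-central.

\begin{remark}\label{r.AMY}
Theorems \ref{t.B} and \ref{t.C} are related to the study by Avila, Matheus and Yoccoz \cite{AMY} of the braid group action on the eigenspaces of cyclic covers of the sphere (see also McMullen \cite{McM}). There, the action is generated by explicit complex reflections, and its behavior is governed by the signature of the Hodge form. These eigenspaces are the root components of $H^1(S,\fg_\rho)$ at abelian representations. We use both regimes of the signature. Indefinite signatures give Theorem \ref{t.C}. Middle convolution, in the definite regime, gives Theorem \ref{t.B}; its matrices resemble a block version of the reflections of \cite{AMY}. A relation between Kontsevich--Zorich cocycles and $SU(2)$-character varieties is also exploited in \cite{FGLM}.
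\end{remark}

\subsection{Organization of the paper}

Section \ref{s.twists} shows that a non-ergodic action preserves a semialgebraic hypersurface $H$. In Section \ref{s.hodge}, we prove that the $g_X$-area of $H$ does not depend on $X$, which forces its conormal directions into the kernel of $q$. From then on the problem belongs to algebraic geometry. Section \ref{s.abelian} shows that this kernel is generically zero under the assumptions of Theorem \ref{t.C}. Section \ref{s.spectral} proves Theorem \ref{t.A} by means of spectral curves. The examples of Theorem \ref{t.B} are built in Section \ref{s.matrices}.

\section{Dehn twists}\label{s.twists}

\subsection{The torus attached to a curve}

The construction in this subsection is due to Goldman \cite{Go86}, \cite{Go97}.

Let $\gamma$ be a simple closed curve. It splits $\pi_1(S)$ as an amalgam of two groups over $\langle\gamma\rangle$. If $k\in K$ commutes with $\rho(\gamma)$, we may \emph{twist} $\rho$ by $k$, that is, conjugate by $k$ its restriction to the first group. The Dehn twist $T_\gamma$ is obtained for $k=\rho(\gamma)$.

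Let $\theta(\rho)$ be the point of the alcove representing the class of $\rho(\gamma)$. Let $M_\gamma\subset M$ be the set where the centralizer of $\rho(\gamma)$ has minimal dimension. Its complement is a proper algebraic subset of $M$. On a connected component $U$ of $M_\gamma$, the point $\theta(\rho)$ stays in one open face of the alcove. The centralizer $K_U$ of $\exp\theta(\rho)$ is therefore constant. It is connected because $K$ is simply connected. Let $Z$ be the identity component of its center. The Lie algebra $\fz$ of $Z$ is the direction of the face.

Represent the points of $U$ by homomorphisms with $\rho(\gamma)=\exp\theta(\rho)$. Twisting by $Z$ does not change the centralizer of $\rho$, since this centralizer lies in $K_U$. We get an action of $Z$ on $U$, which is analytic and semialgebraic. Let $\theta'$ be the orthogonal projection of $\theta$ to $\fz$.

\begin{lemma}\label{l.torus}
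For $x\in U$ we have $T_\gamma(x)=\exp(\theta'(x))\cdot x$. The action of $Z$ is trivial if and only if $\theta$ is constant on $U$. Every measurable $T_\gamma$-invariant subset of $U$ is $Z$-invariant modulo null sets.
\end{lemma}

\begin{proof}
For $\xi$ in the Lie algebra $\fk_U$ of $K_U$, let $\xi^\sharp\in T_\rho M$ be the infinitesimal twist by $\xi$. Goldman's formula says that $\omega(\xi^\sharp,u)$ is, up to sign, the scalar product of $\xi$ with the restriction of $u$ to $H^1(\gamma,\fk_\rho)=\fk_U$. On $U$ this restriction is $d\theta(u)\in\fz$. Thus
\begin{equation}\label{e.moment}
\omega(\xi^\sharp,u)=\pm\langle\xi,d\theta(u)\rangle .
\end{equation}
This gives the second assertion. It also gives $\xi^\sharp=0$ for $\xi\in[\fk_U,\fk_U]$. Hence the closed set of $k\in[K_U,K_U]$ for which the twist of $\rho$ by $k$ is conjugate to $\rho$ is open, and it is all of $[K_U,K_U]$. As $\exp(\theta-\theta')$ lies in this group, the first assertion follows.

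Let $Z_0$ be the kernel of the action of $Z$. The action of $Z/Z_0$ is locally free almost everywhere. By \eqref{e.moment}, the map $\exp\theta':U\to Z/Z_0$ is a submersion almost everywhere. So $T_\gamma$ is an ergodic translation on almost every $Z$-orbit, and we conclude by Fubini's theorem.
\end{proof}

\subsection{Invariant hypersurfaces}

The use of the Lie algebra generated by these tori goes back to \cite{PX1} and \cite{GX}. The algebraicity of its leaves is in the spirit of Cantat--Dujardin \cite{CD}.

\begin{proposition}\label{p.hypersurface}
If $\Gamma$ is not ergodic, then it preserves a semialgebraic subset $H\subset M$ of codimension one.
\end{proposition}

\begin{proof}
It suffices to find a semialgebraic set $O$, neither null nor conull, which is invariant modulo null sets. Indeed, the interior of the closure of $O$ is then invariant. Its frontier $H$ separates the connected manifold $M$, so it has codimension one.

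If there is a non-constant invariant rational function $F$ on $M$, we take $O=\{F<c\}$ for a suitable $c$. Assume from now on that there is none.

We first claim that almost every orbit is Zariski dense in $M$. Let $\cO_k$ be the space of restrictions to $M$ of polynomials of degree at most $k$. Let $W(x)\subset\cO_k^*$ be spanned by the evaluations at the points of $\Gamma x$. Outside a proper algebraic subset, $W(x)$ has maximal dimension and is spanned by the evaluations at $g_1x,\dots,g_sx$ for some fixed $g_j\in\Gamma$. The ratios of its Pl\"ucker coordinates are invariant rational functions, so $W(x)$ is constant there. This constant space contains the evaluations at a dense set of points, so it is $\cO_k^*$. This proves the claim.

Choose finitely many curves $\gamma$ whose twists generate $\Gamma$, and let $M'$ be the intersection of the corresponding sets $M_\gamma$. Let $\mathfrak L$ be the Lie algebra of vector fields on $M'$ generated by the torus actions.

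Suppose that $\mathfrak L$ has constant rank $r<\dim M$ on a non-empty open set. It defines an analytic foliation there. Let $P$ be a plaque. By Chow's theorem, an open piece of $P$ is covered by applying to one point a bounded number of small elements of the tori. This piece lies in a semialgebraic set of dimension $r$. Since $P$ is connected and analytic, its Zariski closure $\overline P$ has dimension $r$. For $y\in P$, each torus orbit through $y$ has an open piece in $P$, so it is contained in $\overline P$. By Lemma \ref{l.torus}, $T_\gamma^{\pm1}(P)\subset\overline P$. Therefore $\Gamma$ preserves $\overline P\cap M$. This holds for every plaque, and contradicts the claim.

Hence, on each of the finitely many components of $M'$, finitely many elements of $\mathfrak L$ span the tangent space at some point, and so at almost every point. These vector fields are semialgebraic. We obtain an open semialgebraic set $M''$ of full measure on which $\mathfrak L$ has full rank.

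Let $O$ be a measurable invariant set, neither null nor conull. By Lemma \ref{l.torus}, $\mathfrak L$ annihilates its characteristic function in the sense of distributions. So $O$ is, modulo a null set, a union of components of $M''$. Such a union is semialgebraic.
\end{proof}

\section{The Hodge norm}\label{s.hodge}

\subsection{Variation of the complex structure}

The next lemma is the version with unitary coefficients of Forni's variational formulas \cite{Fo}. The role of $q$ as an obstruction to invariant vectors was emphasized by Landesman and Litt \cite{LL}.

Let $\mu$ be a smooth Beltrami differential with compact support in $X$, and let $X_t$ be the complex structure defined by $t\mu$, for small $t\in\C$. Every tangent vector to Teichm\"uller space is represented by such a $\mu$. Write $\cH=\cH(X,\rho)$, and let $B_\mu\Phi\in\overline\cH$ be the harmonic projection of the $(0,1)$-form $\mu\Phi$. Thus $B_\mu\Phi=0$ if and only if $\int\mu\, q(\Phi,\Psi)=0$ for all $\Psi\in\cH$.

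\begin{lemma}\label{l.variation}
Let $u\in T_\rho M$ be non-zero. At $t=0$, the derivative $\partial_t\|u\|^2_{X_t}$ is a constant multiple of $\int\mu\,q(\Phi_u,\Phi_u)$, and
$$\partial_t\partial_{\bar t}\log\|u\|^2_{X_t}\geq\|B_\mu\Phi_u\|^2/\|\Phi_u\|^2 .$$
In particular, $X\mapsto\|u\|_X$ is plurisubharmonic.
\end{lemma}

\begin{proof}
Let $I$ be the operator on square integrable $(0,1)$-forms which vanishes on $\overline\cH$ and sends $\bar\partial f$ to $\partial f$ for compactly supported sections $f$. It has norm $1$. An $L^2$-form with components $\varphi,\psi$ of types $(1,0)$, $(0,1)$ is closed if and only if $\varphi-I\psi\in\cH$. Its class is then the sum of $\varphi-I\psi$ and the harmonic projection of $\psi$.

The $(1,0)$-forms of $X_t$ are those with $\psi=t\mu\varphi$. The closed ones are given by $\varphi=(1-tI\mu)^{-1}a$, $a\in\cH$. So $\cH(X_t,\rho)$ is, in cohomology, the graph of a map $\tau:\cH\to\overline\cH$ which is holomorphic in $t$, with $\tau=tB_\mu+O(t^2)$. This graph is isotropic, so $\tau$ is symmetric.

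Normalize $\Phi=\Phi_u$ by $\|\Phi\|=1$, and write $u=(a+\tau a)+\overline{(a+\tau a)}$. Then $\Phi=a+\overline{\tau a}$, so $a=\Phi-\overline{\tau\Phi}+\bar\tau\tau\Phi+O(t^3)$. With $(\cdot,\cdot)$ the hermitian product of $\cH$, we get
$$\tfrac12\|u\|^2_{X_t}=\|a\|^2-\|\tau a\|^2=1-2\Re(\Phi,\overline{\tau\Phi})+2\|\tau\Phi\|^2+O(t^3).$$
The function $(\Phi,\overline{\tau\Phi})$ is holomorphic in $t$. This gives the first derivative. It also shows that the left-hand side of the inequality equals $2\|B_\mu\Phi\|^2-|(\Phi,\overline{B_\mu\Phi})|^2$, which is at least $\|B_\mu\Phi\|^2$.
\end{proof}

\begin{corollary}\label{c.easy}
In Theorem \ref{t.A}, we have $(a)\Rightarrow(b)\Rightarrow(c)\Rightarrow(d)$.
\end{corollary}

\begin{proof}
The first implication holds because $\dim M>0$. The second follows from Lemma \ref{l.torus}, since Dehn twists generate $\Gamma$.

If (d) fails, then $g_X$ does not depend on $X$ by Lemma \ref{l.variation}, so $\Gamma$ acts by isometries. Let $u$ be tangent to $M_\gamma$ at $x$, and put $\xi=d\theta(u)$. By Lemma \ref{l.torus}, $dT^k_\gamma(u)$ is the image of $u+k\xi^\sharp$ under an element of the compact group $Z$. These vectors are bounded, so $\xi^\sharp=0$. By \eqref{e.moment}, $\xi=0$. Thus $\theta$ is constant on each of the finitely many components of $M_\gamma$, and on $M$ by continuity.
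\end{proof}

\subsection{The area of an invariant hypersurface}

Let $H$ be as in Proposition \ref{p.hypersurface}, and let $H^*$ be the set of points near which $H$ is an analytic hypersurface. Let $A(X)$ be the $g_X$-area of $H^*$.

\begin{lemma}
The area $A(X)$ is finite.
\end{lemma}

\begin{proof}
Give $\cR\subset K^n$ the induced metric. We check that the differential of $\cR\to(M,g_X)$ is uniformly bounded. Fix a finite cover of $X$ by relatively compact discs and by punctured discs around the $z_i$. A tangent vector $v$ to $\cR$ is a cocycle, which defines a flat affine bundle over $X$. This bundle has a flat section over each set of the cover. Because $\rho$ is unitary and the classes $C_i$ are fixed, these sections can be chosen at mutual distance $O(|v|)$ on the overlaps, uniformly in $\rho$. Glue them by a fixed partition of unity and differentiate. We obtain a closed form of $L^2$-norm $O(|v|)$ representing the class of $v$.

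Now choose a semialgebraic section of $\cR\to M$ over $H$. Its image is a bounded semialgebraic set of the same dimension as $H$, so it has finite area.
\end{proof}

For $x\in H^*$, let $u_x\in T_xM$ be a non-zero vector which is $\omega$-orthogonal to $T_xH^*$.

\begin{proposition}\label{p.kernel}
For every $X$ and almost every $x\in H^*$, we have $q(\Phi_{u_x},\Psi)=0$ for all $\Psi\in\cH(X,x)$.
\end{proposition}

\begin{proof}
Choose $u_x$ measurably. Dividing the symplectic volume by the conormal covector $\omega(u_x,\cdot)$ gives a measure $m$ on $H^*$, which does not depend on $X$. Since $g_X$ is compatible with $\omega$,
$$A(X)=\int_{H^*}\|u_x\|_X\,dm(x).$$
A $\kappa$-quasiconformal map changes the $L^2$-norm of a $1$-form by a factor at most $\sqrt\kappa$. The same bound therefore holds for Hodge norms and for $A$. So $A$ is continuous, and it is plurisubharmonic by Lemma \ref{l.variation}. As $H^*$ is $\Gamma$-invariant, $A$ is a function of the configuration $(z_1,\dots,z_n)$.

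Let $z_i$ move while the other points stay fixed. When $|z_i-z_j|=\varepsilon$ is small, a radial stretching of dilatation $O(\log(1/\varepsilon))$ brings the configuration back to a compact set. Thus $A=O(\sqrt{\log(1/\varepsilon)})$. A subharmonic function with this growth extends subharmonically across $z_j$. We obtain a subharmonic function on $\PP^1$, which must be constant. Hence $A$ is constant.

Fix $X$ and $\mu$. The functions $t\mapsto\|u_x\|_{X_t}$ are subharmonic and their integral over $x$ is constant. For almost every $x$, the mean value inequality on a fixed small circle is therefore an equality, and the function is harmonic near $0$. By Lemma \ref{l.variation}, $B_\mu\Phi_{u_x}=0$. Apply this to finitely many $\mu$ spanning the tangent space to Teichm\"uller space. An integrable holomorphic quadratic differential orthogonal to all of them is zero.
\end{proof}

\section{Abelian local systems}\label{s.abelian}

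In this section we prove Theorem \ref{t.C}. The form $q$ depends only on a holomorphic bundle attached to $\rho$. This lets us test it near an abelian bundle, even when no abelian representation has its local monodromies in the $C_i$.

\subsection{Setting}

Fix $X=\PP^1\setminus D$, and let $\Omega$ be the canonical bundle of $\PP^1$. A point $\theta\in\ft$ defines a parahoric subalgebra
$$\mathfrak p_\theta=\ft_\C[[z]]\oplus\bigoplus_{\alpha\in R}z^{\lceil-\alpha(\theta)\rceil}\fg_\alpha[[z]]\subset\fg((z)),$$
which depends only on the facet of $\theta$ for the affine root hyperplanes. We say that $\theta$ \emph{has the type of} $C_i$ if this facet contains a point whose exponential lies in $C_i$. The algebras $\mathfrak p_\theta$ of a given type are conjugate under the loop group.

Let $\Bun$ be the stack of torsors under the parahoric group scheme on $\PP^1$ which is constant on $X$ and has these types at the $z_i$. We use two facts.
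\begin{itemize}
\item The stack $\Bun$ is smooth and connected, because $K$ is simply connected \cite{He}.
\item Each $\rho\in M$ extends to a torsor $E_\rho\in\Bun$, and $\ad E_\rho$ is the sheaf of locally bounded holomorphic sections of $\fg_\rho$ \cite{BS}, \cite{BBP}. The Kodaira--Spencer map $T_\rho M\to H^1(\ad E_\rho)$ sends $u$ to its $(0,1)$-part, and is bijective.
\end{itemize}

For $E\in\Bun$, put $\cV(E)=(\ad E)^*\otimes\Omega$. Over $X$, the form $\langle\cdot,\cdot\rangle$ identifies $\cV(E)$ with $\ad E\otimes\Omega$. So $q$ is defined on $H^0(\cV(E))$, and $H^0(\cV(E_\rho))=\cH(X,\rho)$.

\begin{definition}
A torsor $E$ is \emph{non-degenerate} if $H^0(\ad E)=0$ and no non-zero $\Phi\in H^0(\cV(E))$ satisfies $q(\Phi,\cdot)=0$.
\end{definition}

\begin{lemma}\label{l.criterion}
If $\Bun$ contains a non-degenerate torsor, then $\Gamma$ is ergodic on $M$.
\end{lemma}

\begin{proof}
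Non-degeneracy is a Zariski open condition. By the two facts above, the set of $\rho$ such that $E_\rho$ is degenerate is locally a proper complex analytic subset in the base of a versal deformation. It has real codimension at least two in $M$. If $\Gamma$ were not ergodic, Propositions \ref{p.hypersurface} and \ref{p.kernel} would place almost all of a hypersurface in this set.
\end{proof}

\subsection{The indefinite case}

Choose $\theta_i\in\ft$ having the type of $C_i$. Gluing the algebras $\mathfrak p_{\theta_i}$ to the trivial bundle on $X$ gives a torsor $E_0\in\Bun$ with
$$\cV(E_0)=(\ft_\C\otimes\Omega)\oplus\bigoplus_{\alpha\in R}\Omega\Big(\sum_i\lceil\alpha(\theta_i)\rceil z_i\Big).$$
Let $V_\alpha$ be the space of sections of the summand indexed by $\alpha$, and put
$$p_\alpha=\sum_i\lceil\alpha(\theta_i)\rceil-1 .$$
Then $\dim V_\alpha=p_\alpha$ when $p_\alpha\geq0$.

\begin{remark}
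Suppose that $\ell$ of the numbers $\alpha(\theta_i)$ are equal to $a\in(0,1)$ and that the remaining one is $-\ell a$. Then $(p_{-\alpha},p_\alpha)=(\lceil\ell a-1\rceil,\lceil\ell(1-a)-1\rceil)$ is the signature of the Hodge form in the main theorem of \cite{AMY}.
\end{remark}

\begin{proposition}\label{p.indefinite}
If $p_\alpha\geq1$ for all $\alpha\in R$, then $\Gamma$ is ergodic on $M$.
\end{proposition}

\begin{proof}
We have $H^0(\cV(E_0))=\bigoplus V_\alpha$ and $H^1(\cV(E_0))=\ft_\C^*$. For suitably normalized root vectors, $q(\Phi,\Psi)=\sum_\alpha\Phi_\alpha\Psi_{-\alpha}$.

Choose $e\in H^1(\ad E_0)=(\bigoplus V_\alpha)^*$ which is non-zero on $V_\alpha$ exactly when $\alpha$ or $-\alpha$ is simple. Since $\Bun$ is smooth, $e$ is the Kodaira--Spencer class of a family $E_s$ over a disc. The groups $H^0(\cV(E_s))$ and $H^1(\cV(E_s))$ are the kernel and cokernel of a holomorphic family of maps $f(s):\bigoplus V_\alpha\to\ft_\C^*$, where $f(0)=0$ and $f'(0)$ is the cup product with $e$. Explicitly,
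$$f'(0)\Phi=\pm\sum_\alpha e(\Phi_\alpha)\,\alpha .$$
This map is onto. So for small $s\neq0$ we have $H^0(\ad E_s)=0$, and $H^0(\cV(E_s))$ converges, as $s\to0$, to
$$W=\{\Phi:\ e(\Phi_\alpha)=e(\Phi_{-\alpha})\text{ for all simple }\alpha\}.$$
By Lemma \ref{l.criterion}, it suffices to show that $q$ has no kernel on $W$.

The space $W$ is the $q$-orthogonal sum of its intersections $W_\alpha$ with the spaces $V_\alpha\oplus V_{-\alpha}$, and $W_\alpha$ projects onto both $V_\alpha$ and $V_{-\alpha}$. Let $\Phi\in W_\alpha$ lie in the kernel. From $q(\Phi,\Phi)=2\Phi_\alpha\Phi_{-\alpha}=0$, one of the two components vanishes, say $\Phi_{-\alpha}$. Pick $\Psi\in W_\alpha$ with $\Psi_{-\alpha}\neq0$. Then $\Phi_\alpha\Psi_{-\alpha}=0$, so $\Phi=0$.
\end{proof}

\subsection{Application}

\begin{proof}[Proof of Theorem \ref{t.C}]
(i) Let $C_1,\dots,C_4$ be regular, and choose $\theta_i$ arbitrarily for $i>4$. Any point outside the affine root hyperplanes has the type of a regular class. We can therefore choose $\theta_1,\dots,\theta_4$ so that $\theta_1$, $\theta_2$, $-\theta_3$ and $-\sum_{i\geq4}\theta_i$ lie in the open fundamental alcove. Since $\lceil x\rceil+\lceil y\rceil\geq\lceil x+y\rceil$, we get $p_\alpha\geq1$ for every $\alpha$.

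(ii) The short roots generate the root lattice. So for a class as in (ii), there is a root of each length taking a non-integral value on it. Assign five such indices $i$ to each root $\alpha$. Using the Weyl group, choose $\theta_i$ for these indices so that $\exp\theta_i\in C_i$ and $\lceil\alpha(\theta_i)\rceil-\alpha(\theta_i)\geq1/2$. Choose the remaining $\theta_i$ arbitrarily. Translating $\theta_1$ by the coroot lattice, we can arrange that $|\alpha(\sum\theta_i)|\leq1$ for all $\alpha$. Then $p_\alpha\geq-1+5/2-1>0$.
\end{proof}

\section{Spectral curves}\label{s.spectral}

In this section $K=SU(N)$, and we prove the implication $(d)\Rightarrow(a)$ of Theorem \ref{t.A}. We fix $X$ for which (d) holds.

\subsection{Setting}

The theorem of Mehta and Seshadri \cite{MS} (see also \cite{TZ}) identifies $M$, as a real analytic manifold, with a moduli space of stable parabolic bundles of rank $N$ on $(\PP^1,D)$. This is a smooth irreducible complex variety. Let $d\geq1$ be its dimension, and let $\pi:T^*M\to M$ be its holomorphic cotangent bundle.

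A point of $T^*M$ is a \emph{Higgs bundle} $\cE=(E,\Phi)$, where $E\in M$ and $\Phi:E\to E\otimes\Omega(D)$ has residues which strictly decrease the parabolic flags. The fiber at $\rho$ is $\cH(X,\rho)$. Up to non-zero constants, $q(\Phi,\Psi)=\tr(\Phi\Psi)$, and $\Phi_u$ is the $(1,0)$-part of the covector $\omega(u,\cdot)$.

The Hitchin map is
$$h:T^*M\to\mathbb A=\bigoplus_{k=0}^{N-1}H^0(\Omega^{k+1}(kD)),\qquad h(E,\Phi)=\Big(\frac{\tr\Phi^{k+1}}{k+1}\Big)_k .$$
We recall its standard properties \cite{Hi}, \cite{BNR}, \cite{Mk}. A point $b\in\mathbb A$ determines a characteristic polynomial, hence a spectral curve in the total space of $\Omega(D)$. This curve may be reducible or non-reduced. A Higgs bundle with $h(\cE)=b$ is a sheaf on it, with a filtration by subsheaves giving the parabolic structure. The identity component $J_b$ of the Picard group of the curve acts on such objects by tensor product. Its Lie algebra is $\bigoplus_kH^1(\Omega(D)^{-k})=\mathbb A^*$, and $\xi\in\mathbb A^*$ acts by the Hamiltonian vector field of $\xi\circ h$. In particular, the components of $h$ Poisson commute. Stability being an open condition, the orbit map $J_b\dashrightarrow T^*M$ of $\cE$ is defined on a Zariski open neighborhood of the identity.

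We write $\cT=H^1(\Omega(D)^{-1})\subset\mathbb A^*$ for the summand dual to $\tr\Phi^2$, and $\cB$ for the closure of the image of $h$. The argument for the next lemma is Laumon's \cite{La}.

\begin{lemma}\label{l.finite}
For $E$ in a dense Zariski open subset of $M$, the map $h:T^*_EM\to\cB$ is finite and surjective. In particular, $\dim\cB=d$.
\end{lemma}

\begin{proof}
Suppose that the general $E$ carries a non-zero nilpotent $\Phi$. Then $T^*M$ has a non-zero local holomorphic section with nilpotent values. After shrinking its domain, the subbundles $\ker\Phi^j$ vary in a family. So every Kodaira--Spencer class is represented by endomorphisms preserving them. The trace of the product of $\Phi$ with such an endomorphism is zero. Thus $\Phi$ vanishes on $T_EM$, a contradiction.

For general $E$, the weighted homogeneous map $h|_{T^*_EM}$ therefore vanishes only at the origin, so it is finite. Poisson commutation gives $\dim\cB\leq d$, and $\cB$ is irreducible.
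\end{proof}

\subsection{Period coordinates}

Let $\Sigma=\Sigma(b)=\Sigma_1\sqcup\dots\sqcup\Sigma_m$ be the normalization of the union of the components of the spectral curve other than the zero section. Let $e_j$ be the multiplicity of $\Sigma_j$, and $g_j$ its genus. The eigenvalue of $\Phi$ is a $1$-form $\lambda$ on $\Sigma$. It is holomorphic, because the residues of $\Phi$ are nilpotent. It is non-zero on each component, so $g_j\geq1$.

Let $\cB^\circ$ be a smooth dense Zariski open subset of $\cB$ over which the curves $\Sigma(b)$ form a smooth family, with locally constant multiplicities and ramification indices over $D$. We shrink it when needed.

For $v\in T_b\cB^\circ$, let $\delta_v\lambda$ be the derivative of $\lambda$ taken with the point of $\PP^1$ held fixed. It is holomorphic on $\Sigma$. Indeed, above $X$ we have locally $\lambda=y\,dz$ with $y$ holomorphic, and $\delta_v\lambda=\dot y\,dz-\dot z\,dy$ in any local trivialization of the family. Above $z_i$, a root of $z-z_i$ is a local coordinate for the whole family. The periods of $\delta_v\lambda$ are the derivatives of the periods of $\lambda$.

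\begin{proposition}\label{p.periods}
Let $b\in\cB^\circ$. The map $v\mapsto\delta_v\lambda$ is an isomorphism from $T_b\cB^\circ$ to $H^0(\Sigma,\Omega_\Sigma)$. If $h(\cE)=b$ and $dh$ has rank $d$ at $\cE$, then the quotient $A_b$ of $J_b$ by the identity component of the stabilizer of $\cE$ maps to $\Pic^0(\Sigma)$ by an isogeny.
\end{proposition}

\begin{proof}
The derivatives of the $\tr\Phi^{k+1}$ along $v$ are determined by $\delta_v\lambda$. So the map is injective, and $d\leq\sum g_j$.

Points $\cE$ as in the statement exist, after shrinking $\cB^\circ$. The tangent space to the orbit of $\cE$ is spanned by the Hamiltonian fields, so $\dim A_b=d$. The pull-back of $\cE$ to $\Sigma_j$, modulo torsion, is a vector bundle of rank between $1$ and $N$. Taking determinants, we see that the stabilizer of $\cE$ has finite image in $\Pic^0(\Sigma)$. The surjection $J_b\to\Pic^0(\Sigma)$ thus factors through $A_b$, and $d\geq\sum g_j$. Both assertions follow.
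\end{proof}

Consequently, the classes $x_j=\Re[\lambda|_{\Sigma_j}]\in H^1(\Sigma_j,\R)$ form a system of real analytic local coordinates on $\cB^\circ$. We fix a small open set $\cB'\subset\cB^\circ$ which is a product of balls in these coordinates.

\subsection{Intersection numbers}

For each $j$, the equations of the images of the curves $\Sigma_j(b)$, $b\in\cB'$, span a linear system on the ruled surface which compactifies $\Omega(D)$. This system contains all the dilates $t\Sigma_j(b)$, $t\in\C^*$, and it has no fixed component. Blowing up, we obtain a smooth rational surface $Y$ on which these systems become base point free systems $\Lambda_1,\dots,\Lambda_m$.

The members of $\Lambda_j$ indexed by $\cB'$ span $\Lambda_j$, so a general one avoids any given finite set. In particular, it contains no exceptional curve, and it is the image of $\Sigma_j(b)$ in $Y$. We denote its class by $\sigma_j$.

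\begin{lemma}\label{l.upper}
We have $\big(\sum_je_j\sigma_j\big)^2\leq2d-2$.
\end{lemma}

\begin{proof}
For parabolic Higgs bundles $\cE_1,\cE_2$, let $\Ext^i(\cE_1,\cE_2)$ be the hypercohomology of the complex
\begin{equation}\label{e.complex}
\mathcal{P}(E_1,E_2)\longrightarrow\mathcal{P}^+(E_1,E_2)\otimes\Omega(D),\qquad f\mapsto\Phi_2f-f\Phi_1,
\end{equation}
where $\mathcal P$ and $\mathcal P^+$ are the sheaves of parabolic and strongly parabolic homomorphisms. These groups fit in the usual long exact sequences, and $\Ext^i(\cE_1,\cE_2)$ is dual to $\Ext^{2-i}(\cE_2,\cE_1)$. For $\cE\in T^*M$, the group $\Ext^1(\cE,\cE)$ is the tangent space to $T^*M$, of dimension $2d$. See \cite{Yo}. The Euler characteristic $\chi(\cE_1,\cE_2)$ depends only on ranks, degrees and parabolic multiplicities.

Let $\cE\in T^*M$ be general. Let $\cE'\neq0$ be the saturation of the image of $\Phi^N$, and let $\cE''=\cE/\cE'$, both with the induced parabolic structures. As $\Phi$ is generically invertible on $\cE'$ and nilpotent on $\cE''$, we have $\Hom(\cE',\cE'')=0$. By duality, $\Ext^2(\cE'',\cE')=0$. We now argue as in Mukai's lemma \cite{Mu}. In the composition
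$$\Ext^1(\cE,\cE')\to\Ext^1(\cE',\cE')\to\Ext^1(\cE',\cE),$$
the first map is onto and the second is injective. This composition factors through $\Ext^1(\cE,\cE)$. So $\dim\Ext^1(\cE',\cE')\leq2d$, and $-\chi(\cE',\cE')\leq2d-2$.

Take two general points $\cE_1,\cE_2$, lying over $b_1,b_2\in\cB'$. Then $\chi(\cE_1',\cE_2')=\chi(\cE',\cE')$. The spectral curves of $\cE_1'$ and $\cE_2'$ have no common component. For this pair, \eqref{e.complex} is therefore an injective map between bundles of the same rank, and $-\chi(\cE'_1,\cE'_2)$ is the number of zeros of its determinant. Over $X$, this determinant is the resultant of the two characteristic polynomials. Hence $-\chi(\cE'_1,\cE'_2)$ is at least the number of intersections of the two spectral curves above $X$, counted with multiplicities.

Finally, for general $b_1,b_2$, the images of $\Sigma(b_1)$ and $\Sigma(b_2)$ in $Y$ meet neither above $D$ nor on an exceptional curve. So this last number is at least $(\sum e_j\sigma_j)^2$.
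\end{proof}

\begin{proposition}\label{p.structure}
For general $b\in\cB'$, one of the following holds:
\begin{itemize}
\item[(1)] all the curves $\Sigma_j(b)$ have genus one, and they are dilates of each other;
\item[(2)] $m=1$ and $g_1=d\geq2$. The map $\cB^\circ\to\Lambda_1$ is birational, the curve $\Sigma(b)$ is embedded in $Y$, and $\Lambda_1$ cuts out on it the complete canonical system.
\end{itemize}
\end{proposition}

\begin{proof}
Let $\mathcal N_j$ be the pull-back to $\Sigma_j$ of the line bundle of $\Lambda_j$. Its degree is $\sigma_j^2$. If $P_j$ is the equation of $\Sigma_j$, then $\delta_vP_j=-(\partial P_j/\partial\lambda)\,\delta_v\lambda$ along $\Sigma_j$. By Proposition \ref{p.periods}, there is thus a non-zero meromorphic section $s$ of $\mathcal N_j\otimes\Omega_{\Sigma_j}^{-1}$ such that the restriction of $\Lambda_j$ to $\Sigma_j$ contains $s\cdot H^0(\Omega_{\Sigma_j})$. The canonical system has no base point, so $s$ is holomorphic. Hence $\sigma_j^2\geq2g_j-2$. Since $d=\sum g_j$, Lemma \ref{l.upper} gives
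\begin{equation}\label{e.pairs}
\sum_{j<k}\sigma_j\cdot\sigma_k\leq m-1 .
\end{equation}

Let $j\neq k$. We cannot have $\sigma_j\cdot\sigma_k=1$, because a curve of positive genus has no base point free system of degree one. Suppose that $\sigma_j\cdot\sigma_k=0$. Then any member of $\Lambda_k$ meeting $\Sigma_j(b)$ contains it. Some dilate of $\Sigma_k(b)$ passes through a general point of $\Sigma_j(b)$, so $\Sigma_j(b)$ is a dilate of $\Sigma_k(b)$.

If the curves were not all dilates of each other, at least $m-1$ pairs would contribute at least $2$ to \eqref{e.pairs}, which is absurd. So they are all dilates of each other. If $m\geq2$, a deformation fixing one component can only dilate the others. By Proposition \ref{p.periods}, all the $g_j$ are then equal to $1$.

It remains to consider $m=1$ and $g_1\geq2$. Lemma \ref{l.upper} now gives $\sigma_1^2=2g_1-2$, so $s$ identifies $\mathcal N_1$ with $\Omega_\Sigma$. Therefore $\Lambda_1$ cuts out the canonical system, and $\dim\Lambda_1=g_1=d$. The map $\cB^\circ\to\Lambda_1$ is injective, hence birational. The general member is smooth by Bertini's theorem.
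\end{proof}

\subsection{Monodromy}

The next proof adapts an idea of Ciliberto and van der Geer \cite{CG}.

\begin{lemma}\label{l.irreducible}
In case (2), the monodromy representation of $\pi_1(\cB^\circ)$ on $H^1(\Sigma,\R)$ is irreducible.
\end{lemma}

\begin{proof}
The representation is semisimple \cite{De}. It is enough to show that an invariant class in $H^1(\Sigma,\Q)\otimes H^1(\Sigma,\Q)$, viewed as a correspondence, acts on $H^1(\Sigma,\Q)$ by a scalar.

View $\cB^\circ$ as an open subset of $\Lambda_1$. Let $\varphi:Y\to\PP^d$ be the morphism defined by $\Lambda_1$, and put
$$F=\{(y,y')\in Y^2:\varphi(y)=\varphi(y')\},\qquad W=\{(y,y',C)\in Y^2\times\Lambda_1:\ y,y'\in C\}.$$
Let $W_1$ be the part of $W$ above $\cB^\circ$, and $W_2$ the part above $Y^2\setminus F$. Both are smooth, irreducible and open in $W$, and $W_2$ is a $\PP^{d-2}$-bundle over $Y^2\setminus F$.

By the theorem of the fixed part \cite{De}, our class is the restriction to $\Sigma^2$ of a class $\xi$ on a smooth compactification of $W_1\cup W_2$. The restriction of $\xi$ to $W_2$ lies in the lowest weight part of $H^2(W_2)$. It is therefore the sum of a class coming from $Y^2$ and a multiple of the hyperplane class of $\Lambda_1$. Since $H^1(Y,\Q)=0$, neither summand contributes to $H^1(\Sigma)\otimes H^1(\Sigma)$.

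Subtracting them, we may assume that $\xi|_{\Sigma^2}$ vanishes outside $F\cap\Sigma^2$. As $\varphi|_\Sigma$ is the canonical map, this set is the diagonal, together with the graph of the hyperelliptic involution if there is one. So $\xi|_{\Sigma^2}$ is a combination of the classes of these curves, which act by $1$ and $-1$.
\end{proof}

\begin{proposition}\label{p.dense}
For almost every $b\in\cB'$, the image of $\exp\cT\subset J_b$ is dense in $\Pic^0(\Sigma(b))$ for the usual topology.
\end{proposition}

\begin{proof}
For $c\in H^1(\Sigma,\R)$, let $\eta_c$ be the holomorphic form with real part $c$. Write $\Tr$ for the trace from $\Sigma$ to $\PP^1$. An element $\mu\in\cT$ maps to $\mu\lambda\in H^1(\Sigma,\cO)$, whose pairing with $\eta_c$ is $\int\mu\Tr(\lambda\eta_c)$. The characters of the real torus $\Pic^0(\Sigma)$ are indexed by the integral classes $c$, and $\cT$ is a complex vector space. So density fails exactly when $\Tr(\lambda\eta_c)=0$ for some integral $c\neq0$.

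Suppose that this happens on a set of positive measure. By analyticity, one class $c=(c_1,\dots,c_m)\neq0$ works for all $b\in\cB'$. Put $q_j=\Tr(\lambda^2|_{\Sigma_j})$, so that $\tr\Phi^2=\sum e_jq_j$. We have $\delta_vq_j=2\Tr(\lambda\,\delta_v\lambda|_{\Sigma_j})$. Thus $q_j$ depends only on the coordinate $x_j$ and is homogeneous of degree two in it. Our assumption reads
$$\sum_j\partial_{c_j}q_j(x_j)=0 .$$
The variables are separated, so each term is constant. Being homogeneous of degree one, each term is zero.

In case (1) of Proposition \ref{p.structure}, choose $j$ with $c_j\neq0$. Then $\eta_{c_j}$ is a non-zero multiple of $\lambda|_{\Sigma_j}$, so $q_j=0$. The other components are dilates of $\Sigma_j$, so all the $q_k$ vanish.

In case (2), consider the real classes $c$ for which $\Tr(\lambda\eta_c)$ vanishes identically on $\cB'$. By analytic continuation, they form a subspace invariant under monodromy. By Lemma \ref{l.irreducible}, it is all of $H^1(\Sigma,\R)$. Taking $\eta_c=\lambda$ gives $q_1=0$.

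In both cases $\tr\Phi^2$ vanishes on $T^*M$, contrary to (d).
\end{proof}

\subsection{End of the proof of Theorem \ref{t.A}}

Suppose that $\Gamma$ is not ergodic, and let $H$ be given by Proposition \ref{p.hypersurface}. There is a polynomial function $P$ on $M$ which vanishes on $H$ but not identically.

For $\mu\in\cT$, the Hamiltonian field of $\mu\circ h$ at $(E,\Psi)$ projects to the vector of $T_EM$ given by $\Phi\mapsto\int\mu\tr(\Phi\Psi)$. By continuity, the conclusion of Proposition \ref{p.kernel} holds at every point of $H^*$. It says that these vectors are tangent to $H^*$. So the Hamiltonian fields of $\cT$ are tangent to the real hypersurface $\pi^{-1}(H^*)$.

A real hypersurface is not contained in a proper complex subvariety. We can therefore choose $E\in H^*$ as in Lemma \ref{l.finite}. Then choose $\cE\in T^*_EM$ at which $h|_{T^*_EM}$ is \'etale, and such that $b=h(\cE)$ satisfies Proposition \ref{p.dense}. The $J_b$-orbit of $\cE$ is tangent to $\ker dh$, which is transverse to $T^*_EM$. Hence the projection of this orbit contains a neighborhood of $E$ in $M$.

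The function $\mu\mapsto P(\pi(\exp(\mu)\cdot\cE))$ is defined and real analytic on the complement of a proper complex analytic subset of $\cT$. This complement is connected. The function vanishes near $0$ by the tangency above, so it vanishes identically. By Propositions \ref{p.periods} and \ref{p.dense}, $\exp\cT$ is dense in $A_b$. So $P\circ\pi$ vanishes on the whole orbit of $\cE$ in $T^*M$. Then $P$ vanishes on an open subset of $M$, a contradiction.

Together with Corollary \ref{c.easy}, this proves Theorem \ref{t.A}. \qed

\section{The exceptional case}\label{s.matrices}

We prove Theorem \ref{t.B} with Katz's middle convolution \cite{Ka}, in the matrix form of Dettweiler and Reiter \cite{DR1}, \cite{DR2}. Its compatibility with braids is known (see also \cite{HF}). The point is to stay within a compact group.

\subsection{Setting}

Put $k=n-1$ and $N=3k$. Choose $g_p=\exp(2\pi ia_p)\in U(3)$, $1\leq p\leq k$, where the $a_p$ are small positive definite hermitian matrices, such that:
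\begin{itemize}
\item the pair $(g_1,g_2)$ is irreducible, and $g_1$, $g_2$, $g_1g_2$ have simple spectrum;
\item $g_3,\dots,g_k$ are scalar;
\item $1$ is not an eigenvalue of $g_1\cdots g_k$.
\end{itemize}
Let $(g_1,g_2)$ vary among irreducible pairs, keeping the classes of $g_1$, $g_2$, $g_1g_2$ fixed. Up to conjugation, the resulting tuples form a manifold $M_0$ of dimension $3\cdot6-2\cdot8=2$. Only two entries are not scalar, so pure braids act trivially on $M_0$.

\subsection{The hermitian form and the operators}

On $(\C^3)^k$, consider the hermitian matrix $Q$ with blocks
$$Q_{pp}=\cot(\pi a_p),\qquad Q_{pr}=i\quad(r<p),\qquad Q_{pr}=-i\quad(r>p).$$
It is positive definite when the $a_p$ are small enough. Let $\iota_p$ be the inclusion of the $p$-th summand, and define
$$L_p(u)=u+i\,\iota_p\big((g_p-1)(Qu)_p\big).$$
The operator $L_p$ acts by $-g_p$ on the $p$-th summand, and by the identity on its $Q$-orthogonal. As $g_p$ commutes with $Q_{pp}$, it belongs to $U(Q)\simeq U(N)$.

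In the coordinates $v_p=(g_p-1)^{-1}u_p$, the operator $L_p$ replaces $v_p$ by
$$-\sum_{r<p}(g_r-1)v_r-g_pv_p+\sum_{r>p}(g_r-1)v_r$$
and fixes the other coordinates. These are the convolution matrices of \cite{DR2}, with parameter $-1$. Applying $L_k,\dots,L_1$ in turn shows that $L_1\cdots L_k$ acts by $-1$ on $\{\sum u_p=0\}$, and by $-g_1\cdots g_k$ on the quotient.

No $g_p$ has the eigenvalue $1$, and the $L_p$ have no common non-zero fixed vector because $Q$ is invertible. So $(L_1,\dots,L_k)$ is the middle convolution of $(g_1,\dots,g_k)$. We use the following results of \cite{DR1}, \cite{DR2}: on irreducible tuples of rank at least two, middle convolution preserves irreducibility, is injective on conjugacy classes, and commutes with the action of the braid group on conjugacy classes.

\subsection{Proof of Theorem \ref{t.B}}

The conjugacy classes of $L_1,\dots,L_k$ and of $(L_1\cdots L_k)^{-1}$ are non-central, and they do not depend on the point of $M_0$. Multiplying by suitable scalars with product $1$, we obtain classes $C_1,\dots,C_n$ of $SU(N)$ and a continuous injection $M_0\to M$. Its image is fixed pointwise by $\Gamma$.

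Three of the classes have multiplicities $(N-3,1,1,1)$ and dimension $6N-12$. The other $k-2$ have multiplicities $(N-3,3)$ and dimension $6N-18$. Therefore
$$\dim M=3(6N-12)+(k-2)(6N-18)-2(N^2-1)=2 .$$
By invariance of domain, the image of $M_0$ is open. Since $M$ is connected and the action is analytic, $\Gamma$ acts trivially on $M$. \qed

\end{document}
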